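\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\F}{\mathcal{F}}
\newcommand{\RR}{\mathbb{R}}

\begin{document}

\title{A short proof that isometries between leaf spaces are smooth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 53C12, Secondary 57R30}

\keywords{Singular Riemannian foliations, Myers--Steenrod theorem, orbit spaces}

\begin{abstract}
Alexandrino and Radeschi proved that an isometry between the leaf spaces of two singular Riemannian foliations with closed leaves is smooth, provided that it preserves the codimension of the leaves. We give a short and elementary proof, by induction on the dimension. It makes no use of the codimension hypothesis, and so shows that every isometry between such leaf spaces is smooth.
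\end{abstract}

\maketitle

\section{Introduction}

Let $\F$ be a singular Riemannian foliation with closed leaves on a complete Riemannian manifold $M$, for instance the orbit decomposition of an isometric action of a compact connected group. The leaf space $M/\F$ is a metric space under the distance between leaves. It also has a smooth structure in the sense of Schwarz \cite{Schwarz}: its smooth functions are the smooth functions on $M$ that are \emph{basic}, that is, constant on leaves. A map $\varphi$ between leaf spaces is \emph{smooth} if $\varphi^*f$ is smooth whenever $f$ is.

Distance preserving bijections between Riemannian manifolds are smooth, by the theorem of Myers and Steenrod \cite{MyersSteenrod}. Alexandrino and Lytchak \cite[Question 1.1]{AL} asked whether this remains true for quotients. They showed that it does for quotients that are Riemannian orbifolds, and for orbit spaces of dimension at most three. Alexandrino and Radeschi \cite[Theorem 1.1]{AR} then proved that an isometry between leaf spaces is smooth if it preserves the codimension of the leaves, and they also settled the case of leaf spaces without boundary.

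The purpose of this note is to give a simpler proof of the theorem of Alexandrino and Radeschi. The codimension of the leaves plays no role in it, so we state the result without that hypothesis.

\begin{theorem}\label{main}
For $i=1,2$, let $\F_i$ be a singular Riemannian foliation with closed leaves on a complete Riemannian manifold $M_i$. Then every isometry $\varphi:M_1/\F_1\to M_2/\F_2$ is smooth.
\end{theorem}

The proof allows disconnected leaves, and so covers the orbit spaces of all proper isometric actions. This answers the question of \cite{AL}, which to our knowledge was open.

\begin{remark}
After a reduction to Euclidean space, the proof in \cite{AR} shows that $\varphi$ preserves the mean curvature of the leaves. For this it uses the structure of the orbifold part of the leaf space and a focal index formula, both from \cite{LT}. It then shows that $\varphi$ is $C^1$, that $\varphi^*$ commutes weakly with the Laplacians across the singular strata, and concludes by elliptic regularity, in the spirit of Terng \cite{Terng}. We keep the reduction and replace all the other steps by Taylor's formula and one lemma about polynomials on lines (Lemma~\ref{lines}). Apart from basic Riemannian geometry, we quote only the closed graph theorem and Whitney's theorem on even functions. In particular, we do not need the description of smooth basic functions by polynomials due to Mendes and Radeschi \cite{MR}.
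\end{remark}

\begin{remark}
Several ingredients are known. The reduction to Euclidean space goes back to Molino \cite{Molino} and is used in \cite{AL,AR}. That invariant polynomials restrict to polynomials on the geodesics of the quotient is pointed out in \cite{AL}, where it is proposed to study this property metrically. Testing smoothness at the origin of polar coordinates through Taylor coefficients is a classical device, see for example \cite{KW}. The new points are Lemma~\ref{lines} and the induction that makes it applicable.
\end{remark}

For representations, the theorem has the following consequence.

\begin{corollary}\label{invariants}
Let $V_i$ be an orthogonal representation of a compact Lie group $G_i$, $i=1,2$. An isometry $V_1/G_1\to V_2/G_2$ that takes the origin to the origin induces an isomorphism of graded algebras $\RR[V_2]^{G_2}\to\RR[V_1]^{G_1}$.
\end{corollary}

Section~\ref{sketch} outlines the argument. Section~\ref{preliminaries} contains the standard facts behind the reduction to Euclidean space, with proofs, since we need them for disconnected leaves. Theorem~\ref{main} and Corollary~\ref{invariants} are proved in Section~\ref{proof}.

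\section{Sketch of the proof of Theorem \ref{main}}\label{sketch}

Suppose for simplicity that the leaves are the orbits of compact groups. There are three steps.

\smallskip
\emph{Step 1: Passing to slices and to their unit spheres.}
Near any point, $\varphi$ is modelled on an isometry $\psi:V_1/G_1\to V_2/G_2$ between the quotients of two slice representations. The unit sphere of $V_1$ has smaller dimension than $M_1$. By induction, $\psi$ is smooth on the quotient of this sphere.

\smallskip
\emph{Step 2: Pulling back polynomials.}
Let $f$ be an invariant homogeneous polynomial of degree $k$ on $V_2$. By Step 1, $g=\psi^*f$ is smooth away from the origin. Short segments normal to the orbits in $V_1$ correspond to segments in $V_2$, so $g$ is a polynomial on every normal line that misses the origin. The key observation is that this property passes from a function to its partial derivatives. The derivatives of $g$ of order $k+1$ decay at infinity, so they vanish, and $g$ is a polynomial.

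\smallskip
\emph{Step 3: Pulling back smooth functions.}
If $f$ is any smooth invariant function, then $\psi^*f$ is smooth in polar coordinates, by Step 1. The terms of its Taylor expansion in the radius are polynomials, by Step 2. Hence it is smooth at the origin.

\section{Preliminaries}\label{preliminaries}

\subsection*{The leaf space}
Ambient manifolds are connected. By a \emph{closed foliation} of a complete Riemannian manifold $M$ we mean a partition $\F$ into closed embedded submanifolds, called leaves and possibly disconnected, such that:
\begin{itemize}
\item[(E)] for any leaves $L,L'$, the distance $d(p,L')$ is the same for all $p\in L$;
\item[(S)] every vector tangent to a leaf extends to a \emph{vertical field}, that is, a smooth vector field on $M$ tangent to all leaves.
\end{itemize}
Singular Riemannian foliations with closed leaves have these properties (see \cite[Chapter 6]{Molino} and \cite[Sections 2 and 3]{MR}), and so do the orbit decompositions of proper isometric actions. We write $L_p$ for the leaf through $p$, and $p^*$ for the same leaf as a point of $M/\F$. By (E), distances can be \emph{lifted}: given $p\in M$ and a leaf $z$, there is $q\in z$ with $d(p,q)=d(p^*,z)$.

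Fix $p\in M$, let $V=\nu_pL_p$ be the normal space, and put $e_p(v)=(\exp_pv)^*$ for $v\in V$. By the tubular neighborhood theorem, if $B\subset V$ is the open ball of sufficiently small radius $\epsilon$ around $0$, then for each $v\in B$ the curve $\exp_p(tv)$, $0\le t\le1$, is the only shortest geodesic from $L_p$ to $\exp_pv$. The next lemma is a form of Molino's homothetic transformation lemma \cite[Lemma 6.2]{Molino}.

\begin{lemma}\label{segments}
Let $v,w\in B$ and $0<t\le 1$.
\begin{enumerate}
\item[(i)] $d(p^*,e_p(v))=|v|$, and $e_p(B)$ is the open $\epsilon$-ball around $p^*$.
\item[(ii)] $e_p(tv)$ is the only point at distance $t|v|$ from $p^*$ and $(1-t)|v|$ from $e_p(v)$.
\item[(iii)] $e_p(v)=e_p(w)$ if and only if $e_p(tv)=e_p(tw)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The equality holds by the choice of $\epsilon$. A shortest geodesic from $p$ to another leaf is a shortest path between the two leaves, so it is normal to $L_p$. This gives the second claim.

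(ii) The point $e_p(tv)$ has these distances, by (i) and the triangle inequality. If $z$ is such a point, lifting gives a broken geodesic of length $|v|$ from $\exp_pv$ through $z$ to $L_p$. It must be the unique shortest one, so $z=e_p(tv)$.

(iii) One direction follows from (i) and (ii). If $e_p(tv)=e_p(tw)$, then $|v|=|w|$, and there is $q\in e_p(w)$ at distance $(1-t)|v|$ from $\exp_p(tv)$. The broken geodesic from $p$ through $\exp_p(tv)$ to $q$ has length $|v|=d(L_p,q)$. So it has no corner, and $q=\exp_pv$.
\end{proof}

We note two consequences. First, a geodesic normal to one leaf is normal to all the leaves it meets: the set of times at which it is normal is closed by (S), and open by (i), because shortest paths between leaves are normal at both ends. Second, by (i) and (ii), isometries match short normal geodesics. Namely, let $\varphi$ be an isometry between leaf spaces with $\varphi(p_1^*)=p_2^*$. For each small $v_1\in\nu_{p_1}L_{p_1}$ there is $v_2\in\nu_{p_2}L_{p_2}$ of the same length with
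\begin{equation}\label{match}
\varphi(e_{p_1}(tv_1))=e_{p_2}(tv_2)\qquad\text{for }0\le t\le1.
\end{equation}

\subsection*{Infinitesimal foliation}
Declare $v,w\in V$ equivalent if $e_p(tv)=e_p(tw)$ for all small $t>0$. This defines a partition $\F_p$ of $V$, the \emph{infinitesimal foliation}, which is invariant under positive homotheties. By Lemma~\ref{segments}, its leaves lie in spheres around $0$, and those in $B$ are the level sets of $e_p|_B$. The following is standard, compare \cite[Proposition 6.5]{Molino} and \cite[Section 3]{MR}.

\begin{lemma}\label{slice}
The partition $\F_p$ is a closed foliation of the Euclidean space $V$, and the metric of $V/\F_p$ is given by
\begin{equation}\label{limit}
d(v^*,w^*)=\lim_{t\to0^+}\frac1t\,d\big(e_p(tv),e_p(tw)\big).
\end{equation}
A basic function $f$ on $M$ is smooth near $p$ if and only if $f\circ\exp_p|_V$ is smooth near $0$.
\end{lemma}

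\begin{proof}
Choose vertical fields whose values at $p$ form an orthonormal basis of $T_pL_p$, and let $\theta^1,\dots,\theta^m$ be their local flows. The map
\[
\Phi(s,v)=\theta^1_{s_1}\circ\dots\circ\theta^m_{s_m}(\exp_pv),\qquad (s,v)\in\RR^m\times V,
\]
has isometric differential at the origin, so it is a chart around $p$. The flows preserve leaves, so $\Phi(s,v)^*=e_p(v)$. Thus, in this chart, the leaves of $\F$ are the products of $\RR^m$ with the leaves of $\F_p$. This proves the last assertion. It also shows that near $0$ the leaves of $\F_p$ are closed submanifolds, and that the $V$-components of vertical fields along $\{0\}\times V$ provide the fields required by (S). Homotheties and cut-off functions extend both facts to all of $V$.

On the ball of radius $r$, the chart distorts distances by a factor that tends to $1$ as $r\to0$. The Euclidean distance from $(0,tv)$ to $\RR^m\times L_{tw}$ is $t\,d(v,L_w)$. Hence the limit in \eqref{limit} exists and equals $d(v,L_w)$. Since the limit depends only on the leaves of $v$ and $w$, property (E) holds.
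\end{proof}

If $\dim V\geq2$, then $\F_p$ restricts to a closed foliation of the round unit sphere of $V$, because spherical distance is an increasing function of Euclidean distance.

\section{Proof of Theorem \ref{main}}\label{proof}

We prove the theorem for all closed foliations, by induction on $\dim M_1$. Fix $p_1\in M_1$ and $p_2\in M_2$ with $\varphi(p_1^*)=p_2^*$. Let $V_i=\nu_{p_i}L_{p_i}$, with unit sphere $S_i$.

By Lemma~\ref{segments}, $e_{p_i}$ identifies a small ball around the origin in $V_i/\F_{p_i}$ with a ball around $p_i^*$. Under these identifications $\varphi$ commutes with homotheties, by \eqref{match}. It therefore extends to a bijection
\[
\psi:V_1/\F_{p_1}\to V_2/\F_{p_2}
\]
that preserves the norm and commutes with positive homotheties. By \eqref{limit}, $\psi$ is an isometry. A smooth basic function on $M_2$, composed with $\exp_{p_2}$ and multiplied by a radial cut-off function, is a smooth basic function on $V_2$. So by Lemma~\ref{slice} it suffices to show that $\psi^*f$ is smooth for every smooth basic function $f$ on $V_2$. This is trivial if $V_1=0$, which covers the case $\dim M_1=0$. Assume $V_1\neq0$.

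The map $\psi$ restricts to an isometry $S_1/\F_{p_1}\to S_2/\F_{p_2}$. If these spaces are finite, the leaves are open and closed in the spheres, which leaves two cases. In the first, $V_1=V_2=\RR$ with points as leaves, and $\psi=\pm\mathrm{id}$. In the second, $S_1$ and $S_2$ are single leaves. Then $t\mapsto f(tv)$, for $v\in S_2$, is a smooth even function. By Whitney's theorem \cite{Whitney} it equals $h(t^2)$ with $h$ smooth, and so $\psi^*f(y)=h(|y|^2)$ is smooth.

From now on we assume that these spaces are infinite. Then $S_1$ and $S_2$ are connected, and no leaf has interior points in $S_1$. So the leaves in $S_1$ have codimension at least $2$ in $V_1$. Since $\dim S_1<\dim M_1$, the induction hypothesis gives
\begin{equation}\label{induction}
\psi^*\big(C^\infty(S_2/\F_{p_2})\big)\subset C^\infty(S_1).
\end{equation}

\begin{proposition}\label{polynomials}
If $f$ is a basic homogeneous polynomial of degree $k$ on $V_2$, then $g=\psi^*f$ is a polynomial on $V_1$.
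\end{proposition}

\begin{proof}
The function $g$ is continuous and positively homogeneous of degree $k$, so it is smooth on $V_1\setminus\{0\}$ by \eqref{induction}. Let $q\neq0$ and $x\in\nu_qL_q$. By \eqref{match}, applied to $\psi$, there are $q',x'\in V_2$ with $g(q+tx)=f(q'+tx')$ for small $t\geq0$. Hence $\partial_t^{k+1}g(q+tx)=0$ at $t=0$. A line normal to one leaf is normal to all the leaves it meets. So if such a line misses the origin, this argument applies at each of its points, and $g$ restricts on it to a polynomial of degree at most $k$. We now use the following lemma, which does not involve foliations.

\begin{lemma}\label{lines}
Let $L$ be a submanifold of the unit sphere of a Euclidean space $V$, of codimension at least $2$ in $V$. Let $g\in C^\infty(V\setminus\{0\})$ be positively homogeneous of degree $k\in\{0,1,2,\dots\}$. Suppose that $g$ is a polynomial of degree at most $k$ on every normal line of $L$ that misses the origin. Then all partial derivatives of $g$ of order $k+1$ vanish on $L$.
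\end{lemma}

\begin{proof}
Let $N$ be the set of pairs $(q,x)$ with $q\in L$ and $x\in\nu_qL\setminus\RR q$. It is open in the normal bundle, and it meets every fiber by the assumption on the codimension. Let $\mathcal P$ be the space of all $u\in C^\infty(V\setminus\{0\})$ such that $u(q+tx)$ is a polynomial in $t$ of degree at most $k$ for every $(q,x)\in N$. We claim that $\mathcal P$ is closed under directional derivatives $\partial_a$, $a\in V$.

Fix $u\in\mathcal P$ and $(q,x)\in N$. If $(q(s),x(s))$ is a curve in $N$ through $(q,x)$, then
\[
\partial_s|_{s=0}\;u\big(q(s)+tx(s)\big)=du_{q+tx}\big(q'(0)+tx'(0)\big)
\]
is again a polynomial in $t$ of degree at most $k$. For $a\in\nu_qL$, take the curve $(q,x+sa)$. For an eigenvector $a\in T_qL$ of the shape operator in the direction $x$, with eigenvalue $\lambda$, take $q'(0)=a$ and $x(s)$ parallel in the normal bundle, so that $x'(0)=-\lambda a$. The resulting polynomials are, respectively,
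\[
t\cdot\partial_au(q+tx)\qquad\text{and}\qquad(1-\lambda t)\cdot\partial_au(q+tx).
\]
The function $t\mapsto\partial_au(q+tx)$ is continuous on all of $\RR$. So in each case the polynomial vanishes at the root of the first factor, if there is one, and is divisible by that factor. Hence $\partial_au(q+tx)$ is itself a polynomial of degree at most $k$. The shape operator is symmetric, so the vectors $a$ considered span $V$. The claim follows by linearity.

Since $g\in\mathcal P$, every partial derivative $u$ of $g$ of order $k+1$ lies in $\mathcal P$. But $u$ is homogeneous of degree $-1$. So for $(q,x)\in N$ the polynomial $u(q+tx)$ tends to $0$ as $t\to\infty$, and is therefore zero. In particular $u(q)=0$.
\end{proof}

Apply the lemma to each leaf in $S_1$. The derivatives of $g$ of order $k+1$ vanish on $S_1$, and hence on the connected set $V_1\setminus\{0\}$. So $g$ is a polynomial.
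\end{proof}

\begin{remark}
The roots of the factors $1-\lambda t$ are the focal distances of $L$, see \cite[Section 4.1]{PT}. In \cite{AR} they are shown to agree for the two foliations, with multiplicities, and this is where the codimension hypothesis enters. Here it only matters that they are real.
\end{remark}

The induction, and with it the proof of Theorem~\ref{main}, is completed by the following.

\begin{proposition}\label{smooth}
If $f$ is a smooth basic function on $V_2$, then $g=\psi^*f$ is smooth on $V_1$.
\end{proposition}

\begin{proof}
The space $C^\infty(S_2/\F_{p_2})$ is a closed subspace of the Fr\'echet space $C^\infty(S_2)$. The linear map $\psi^*$ from this subspace to $C^\infty(S_1)$, given by \eqref{induction}, preserves the supremum norm, so its graph is closed. By the closed graph theorem \cite[Theorem 2.15]{Rudin}, it is continuous. It therefore takes the smooth curve $r\mapsto f(r\,\cdot)|_{S_2}$, $r\geq0$, to a smooth curve in $C^\infty(S_1)$, and commutes with differentiation in $r$. In other words, $G(r,v)=g(rv)$ is smooth on $[0,\infty)\times S_1$, and
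\[
\frac1{k!}\,\partial_r^kG(0,\cdot)=(\psi^*f_k)|_{S_1},\qquad\text{where}\quad f_k(w)=\frac1{k!}\,\partial_r^k|_{r=0}\,f(rw).
\]
Here $f_k$ is the term of degree $k$ in the Taylor series of $f$ at $0$. It is basic because $f(r\,\cdot)$ is basic for $r\geq0$. By Proposition~\ref{polynomials}, $\psi^*f_k$ is a polynomial, homogeneous of degree $k$.

For any $m$, Taylor's formula in $r$ with integral remainder gives a smooth function $R$ on $[0,\infty)\times S_1$ such that
\[
g(y)=\sum_{k=0}^m\psi^*f_k(y)+|y|^{m+1}R\big(|y|,y/|y|\big)\qquad\text{for }y\neq0.
\]
The derivatives of order $j$ of the last term are $O(|y|^{m+1-j})$ as $y\to0$. So this term, extended by zero, is of class $C^m$ on $V_1$. Since $g$ is continuous, it is $C^m$ for every $m$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{invariants}]
The isometry commutes with positive homotheties, by Lemma~\ref{segments}(ii) at $p=0$, where $\epsilon$ is arbitrary. By the theorem just proved for closed foliations, the pull-back of a homogeneous invariant polynomial is smooth on $V_1$. Being also positively homogeneous, it is a polynomial of the same degree. The same applies to the inverse isometry.
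\end{proof}

\begin{thebibliography}{99}

\bibitem{AL}
M.~M. Alexandrino and A. Lytchak, \emph{On smoothness of isometries between orbit spaces}, Riemannian geometry and applications, Proceedings RIGA 2011, 17--28; arXiv:1107.2563.

\bibitem{AR}
M.~M. Alexandrino and M. Radeschi, \emph{Isometries between leaf spaces}, Geom. Dedicata \textbf{174} (2015), 193--201; arXiv:1111.6178.

\bibitem{KW}
J.~L. Kazdan and F.~W. Warner, \emph{Curvature functions for open $2$-manifolds}, Ann. of Math. (2) \textbf{99} (1974), 203--219.

\bibitem{LT}
A. Lytchak and G. Thorbergsson, \emph{Curvature explosion in quotients and applications}, J. Differential Geom. \textbf{85} (2010), 117--139.

\bibitem{MR}
R.~A.~E. Mendes and M. Radeschi, \emph{A slice theorem for singular Riemannian foliations, with applications}, Trans. Amer. Math. Soc. \textbf{371} (2019), 4931--4949; arXiv:1511.06174.

\bibitem{Molino}
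P. Molino, \emph{Riemannian foliations}, Progress in Mathematics, vol.~73, Birkh\"auser, Boston, 1988.

\bibitem{MyersSteenrod}
S.~B. Myers and N.~E. Steenrod, \emph{The group of isometries of a Riemannian manifold}, Ann. of Math. (2) \textbf{40} (1939), 400--416.

\bibitem{PT}
R.~S. Palais and C.-L. Terng, \emph{Critical point theory and submanifold geometry}, Lecture Notes in Mathematics, vol.~1353, Springer, Berlin, 1988.

\bibitem{Rudin}
W. Rudin, \emph{Functional analysis}, 2nd ed., McGraw-Hill, New York, 1991.

\bibitem{Schwarz}
G.~W. Schwarz, \emph{Lifting smooth homotopies of orbit spaces}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{51} (1980), 37--135.

\bibitem{Terng}
C.-L. Terng, \emph{Isoparametric submanifolds and their Coxeter groups}, J. Differential Geom. \textbf{21} (1985), 79--107.

\bibitem{Whitney}
H. Whitney, \emph{Differentiable even functions}, Duke Math. J. \textbf{10} (1943), 159--160.

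\end{thebibliography}

\end{document}
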